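# Yudovich theory without incompressibility

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $\partial_t\rho+(k*\rho)\cdot\nabla\rho=0$ in $\mathbb R^n$, where $k$ is an arbitrary $C^2$ kernel, homogeneous of degree $1-n$. The velocity may have unbounded divergence. We prove global existence, uniqueness and Hölder stability for all data in $L^1\cap L^\infty$. We also prove uniqueness in Yudovich's classes of unbounded functions, and we find the sharp threshold for existence there. Solutions are global if $\|\rho_0\|_p=o(\log p)$, and exist locally if $\|\rho_0\|_p=O(\log p)$. For the Cauchy kernel, an explicit datum of the second kind blows up exactly at time $\pi/4$, and any faster growth allows instantaneous nonexistence.

## 1. Introduction

Let $n\ge2$, and let $k\in C^2(\mathbb R^n\setminus\{0\};\mathbb R^n)$ be homogeneous of degree $1-n$. We assume nothing about its parity or its divergence. Consider
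$$\partial_t\rho+v\cdot\nabla\rho=0,\qquad v=k*\rho,\qquad \rho|_{t=0}=\rho_0. \tag{1.1}$$
A weak solution on $[0,T]$ satisfies
$$\int_0^T\!\!\int\rho\,(\partial_t\varphi+v\cdot\nabla\varphi+\varphi\operatorname{div}v)\,dx\,dt+\int\rho_0\,\varphi(0,\cdot)\,dx=0 \tag{1.2}$$
for all $\varphi\in C_c^\infty([0,T)\times\mathbb R^n)$. Negative times are covered by replacing $k$ with $-k$.

### Known results

For the planar Euler kernel, Yudovich proved well-posedness for bounded vorticity [Y1], and later for certain unbounded vorticities [Y2]. The theory extends to other divergence-free kernels [CrS, IKKL]. The bounded theory also holds for the aggregation equation in conservation form [BLL].

For general kernels, Cantero [Can] proved well-posedness for Hölder continuous data. For odd $k$, Cantero, Mateu, Orobitg and Verdera [CMOV] proved that $C^{1+\gamma}$ patches remain $C^{1+\gamma}$, extending [Ch, BC]. Their solution was shown to be unique only among $C^{1+\gamma}$ patches. They pointed out that no well-posedness theory for bounded data was available, even for the Newtonian kernel or the Cauchy kernel.

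For the planar Cauchy kernels $e^{i\theta}/(2\pi z)$ and bounded, compactly supported data, Clop and Sengupta [CS] then proved existence. Very recently, Cantero, Clop, Faraco, Horas, Mateu, Orobitg and Sengupta [CCF] proved uniqueness and a stability estimate in the same setting. Both papers use the fact that $\bar\partial v$ is bounded for these kernels, so that the flow is quasiconformal. A general kernel has no such structure.

### New results

**Theorem 1 (bounded data).** For every $\rho_0\in L^1\cap L^\infty$ and every $T>0$, (1.1) has exactly one weak solution in $L^\infty(0,T;L^1\cap L^\infty)$. It equals $\rho_0\circ X_t^{-1}$, where the flow maps $X_t$ of $v$ are homeomorphisms preserving null sets.

If two data have norm at most $A$ in $L^1\cap L^\infty$, then
$$\sup_{t\le T}\big(\|\tilde X_t-X_t\|_\infty+\|\tilde v_t-v_t\|_\infty\big)\le C\|\tilde\rho_0-\rho_0\|_1^{\alpha}, \tag{1.3}$$
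where $C,\alpha>0$ depend only on $k,A,T$. On this set of data, $\rho_0\mapsto\rho$ is continuous from $L^1$ to $C([0,T];L^q)$ for $1<q<\infty$.

In particular, every measurable set of finite measure has a unique evolution as a patch. The regular patches of [CMOV] are unique among all bounded integrable weak solutions, and they are stable under rough perturbations.

Call a nondecreasing function $\Theta:[1,\infty)\to[1,\infty)$ *admissible* if
$$\int_1^\infty\frac{dp}{p\,\Theta(p)}=\infty \tag{1.4}$$
and $\Theta(p)=O(p)$. The last condition is used only in Section 7. Examples are $1$, $\log(ep)$, and functions growing like $\log p\,\log\log p$. Define the space $Y^\Theta$ by the norm $\sup_{p\ge1}\|f\|_p/\Theta(p)$. A *Yudovich solution* on $[0,T]$ is a weak solution in $L^\infty(0,T;Y^\Theta)$ for some admissible $\Theta$.

**Theorem 2 (uniqueness).** For every admissible $\Theta$ and every $\rho_0\in Y^\Theta$, (1.1) has at most one weak solution in $L^\infty(0,T;Y^\Theta)$.

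For $f\in L^1$ put
$$\kappa(f)=\limsup_{p\to\infty}\frac{\|f\|_p}{\log p}.$$

**Theorem 3 (unbounded data).** There is $C_*=C_*(k)>0$ with the following property. If $\rho_0\in L^1$ and $C_*\kappa(\rho_0)T<1$, then (1.1) has exactly one Yudovich solution on $[0,T]$. It lies in $L^\infty(0,T;Y^{\log(ep)})$, and
$$\kappa(\rho_t)\le\frac{\kappa(\rho_0)}{1-C_*\kappa(\rho_0)t}.$$
In particular, the solution is global if $\kappa(\rho_0)=0$.

The Euler equation is globally well posed in every admissible $Y^\Theta$. For general kernels, however, Theorem 3 is sharp.

**Theorem 4 (blow-up and nonexistence).** Let $n=2$ and $k(z)=1/(\pi z)$.

(a) For
$$\rho_0(z)=-\operatorname{sgn}(\operatorname{Re}z^2)\,\log\log(e/|z|)\,\chi_{\{|z|<1\}},$$
a Yudovich solution exists on $[0,T]$ if and only if $T<\pi/4$. It satisfies $\kappa(\rho_t)=(1-4t/\pi)^{-1}$.

(b) Let $\Xi:[1,\infty)\to[1,\infty)$ satisfy $\Xi(p)/\log p\to\infty$. There is a compactly supported $\rho_0$ with $\|\rho_0\|_p\le C\,\Xi(p)$ for all $p$, for which no Yudovich solution exists on any time interval.

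### The method

The classical uniqueness proofs estimate the difference of two solutions in a weak norm. No stability estimate of that kind holds here. For example, choose $k$ with $\operatorname{div}v=\rho$, and let $\rho_0=\pm1$ on two finely interlaced halves of a ball $B$. Then $\rho_0$ is weakly small and $v_0$ is uniformly small, but $\int\rho_t=|B|\sinh t$.

We therefore compare the two flows at the level of first derivatives. The relative flow $\Phi_t=\tilde X_t\circ X_t^{-1}$ need not be Lipschitz, so we use truncated difference quotients. If these are small in $L^2$, then $\Phi_t$ agrees with a bi-Lipschitz map $\Psi$ outside a small set. An endpoint form of Calderón's commutator estimate controls the effect of $\Psi$ on $\nabla v$ with no loss of derivatives. The exceptional set contributes an error of the same order, and Osgood's argument applies.

Several ingredients are borrowed.

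- Lipschitz truncation is classical [AF]. Maximal-function estimates for difference quotients of flows go back to Crippa and De Lellis [CDL].
- Conjugation of singular integrals by maps close to the identity in Lipschitz norm is used in [EM].
- Section 3 is a quantitative version of the linear theory in [De, CJMO1, CJMO2].
- Section 7 uses the four-sector configuration of [BaC] and a velocity decomposition in the spirit of [KS].

## 2. Singular integrals

Write $Kf=k*f$ and $Rf=\nabla Kf$. Each entry $S$ of $R$ is a multiple of the identity plus principal value convolution with some $\partial_ik_j$. This kernel is $C^1$ off the origin, homogeneous of degree $-n$, and has mean zero on spheres. Let $M$ be the centered maximal operator. Maximal functions are lower semicontinuous (lsc).

We use the following standard estimates [St, Ha]:
$$\|Rf\|_p\le Cp\|f\|_p,\qquad \|Mf\|_p\le C\|f\|_p\qquad(2\le p<\infty), \tag{2.1}$$
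$$|Kf(x)|\le C\int|x-y|^{1-n}|f(y)|\,dy\le C(\|f\|_{3/2}+\|f\|_{2n}). \tag{2.2}$$
The operator $R$ is also bounded on $L^p$ for $1<p<2$. For continuous $u\in W^{1,1}_{\rm loc}$ and all $x,y$,
$$|u(x)-u(y)|\le C_n|x-y|\big(M\nabla u(x)+M\nabla u(y)\big). \tag{2.3}$$

Calderón's theorem [Cal] states that, for such $S$, Lipschitz $b$ and $1<p<\infty$, the commutator $[b,S]f=bSf-S(bf)$ satisfies
$$\|\nabla[b,S]f\|_p\le C_p\|\nabla b\|_\infty\|f\|_p.$$
Hence the bilinear operator $\mathcal C(b,f)=\nabla[b,S]f-(\nabla b)Sf$ satisfies
$$\|\mathcal C(b,f)\|_p\le C_p\|\nabla b\|_\infty\|f\|_p. \tag{2.4}$$

We need an endpoint version, which is known for smoother kernels [CM, La]. We derive it from (2.4) by truncation, in the spirit of [CPC].

**Lemma 2.1.** If $b$ is Lipschitz, $\nabla b\in L^2$, and $f$ is bounded with compact support, then
$$\|\mathcal C(b,f)\|_2\le C\|\nabla b\|_2\|f\|_\infty.$$

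*Proof.* Let $\|f\|_\infty=1$. Suppose first that $b$ vanishes outside an open set $E$ of finite measure. We claim that
$$\|\mathcal C(b,f)\|_p\le C_p\|\nabla b\|_\infty|E|^{1/p},\qquad1<p<\infty. \tag{2.5}$$
For $f\chi_E$ this is (2.4). For $f'=f\chi_{E^c}$, the Sobolev function $[b,S]f'=bSf'$ vanishes outside $E$, as does $b$. So $\mathcal C(b,f')=0$ a.e. outside $E$. Inside $E$ we have $\mathcal C(b,f')=b\nabla Sf'$. With $d=\operatorname{dist}(\cdot,E^c)$, we have $|b|\le\|\nabla b\|_\infty d$ and $|\nabla Sf'|\le C/d$. This proves (2.5).

In general, let $E_j=\{M\nabla b>2^j\}$ for $j\in\mathbb Z$. By (2.3), the restriction of $b$ to $E_j^c$ has a $C2^j$-Lipschitz extension $b_j$ to $\mathbb R^n$. For large $j$ we have $b_j=b$. By (2.4), $\mathcal C(b_j,f)\to0$ in $L^2$ as $j\to-\infty$. Thus
$$\mathcal C(b,f)=\sum_ju_j,\qquad u_j=\mathcal C(b_{j+1}-b_j,f).$$
The function $b_{j+1}-b_j$ vanishes outside $E_j$. Put $a_j=4^j|E_j|$. For $i\le j$, (2.5) gives
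$$\int|u_i||u_j|\le\|u_i\|_3\|u_j\|_{3/2}\le C2^{(i-j)/3}a_i^{1/3}a_j^{2/3}\le C2^{(i-j)/3}(a_i+a_j).$$
Summing, we get $\|\mathcal C(b,f)\|_2^2\le C\sum_ja_j\le C\|M\nabla b\|_2^2\le C\|\nabla b\|_2^2$. ∎

**Lemma 2.2.** Let $\Psi=\mathrm{id}+\eta$, where $\operatorname{Lip}\eta\le\frac12$ and $\nabla\eta\in L^2$. For $f\in L^2\cap L^\infty$,
$$\big\|\big(R(f\circ\Psi^{-1})\big)\circ\Psi-Rf\big\|_2\le C\|f\|_\infty\|\nabla\eta\|_2.$$

*Proof.* First let $\eta$ be smooth and $f\in C_c^\infty$. The maps $\Psi_\theta=\mathrm{id}+\theta\eta$, $0\le\theta\le1$, are uniformly bi-Lipschitz diffeomorphisms. Put $f_\theta=f\circ\Psi_\theta^{-1}$ and $u_\theta=\eta\circ\Psi_\theta^{-1}$, so that $\partial_\theta f_\theta=-u_\theta\cdot\nabla f_\theta$. For an entry $S$ of $R$, the derivative $\partial_\theta[(Sf_\theta)\circ\Psi_\theta]$ is the composition with $\Psi_\theta$ of
$$u_\theta\cdot\nabla Sf_\theta-S(u_\theta\cdot\nabla f_\theta)=\sum_j\mathcal C_j(u_\theta^j,f_\theta)+S(f_\theta\operatorname{div}u_\theta).$$
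Here $\mathcal C_j$ is the $j$-th component of $\mathcal C$. By Lemma 2.1, the $L^2$ norm of this expression is at most $C\|f\|_\infty\|\nabla\eta\|_2$. Integrate in $\theta$.

For the general case, mollify $\eta$, and approximate $f$ in $L^2$ by test functions bounded by $\|f\|_\infty$. We may pass to the limit because composition with uniformly bi-Lipschitz, locally uniformly convergent maps converges strongly on $L^2$. ∎

## 3. Linear transport

Fix $T$ and an admissible $\Theta$. A *$\Theta$-field* is a Borel vector field on $[0,T]\times\mathbb R^n$, continuous in $x$, such that for some $A$ and all $t$,
$$\|v_t\|_\infty\le A,\qquad\|\nabla v_t\|_p\le Ap\,\Theta(p)\quad(p\ge2).$$
By (2.1) and (2.2), the velocity of a solution in $L^\infty(0,T;Y^\Theta)$ is a $\Theta$-field, after modification on a null set of times.

Morrey's inequality with $p=\log(1/r)$ shows that $v_t$ has modulus of continuity at most $Cr\log(1/r)\Theta(\log(1/r))$ for small $r$. By (1.4) this is an Osgood modulus. So $v$ has a unique flow of homeomorphisms $X_{t,s}$, taking positions at time $s$ to positions at time $t$. We write $X_t=X_{t,0}$. For fixed $A$ and $\Theta$, these flows are equicontinuous in $(t,s,x)$. Spatial mollifications of $v$ obey the same bounds, and their flows converge to $X$ locally uniformly.

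Put $m_t=C_nM\nabla v_t$, with $C_n$ large enough that (2.3) holds and $|\nabla v|+|\operatorname{div}v|\le m$ a.e. For $p\ge1$ write
$$\varepsilon=e^{-p},\qquad\Lambda=\Lambda_p=Bp\,\Theta(2p).$$
Here $B\ge1$ is a constant large enough that $\|m_t\|_{2p}\le\Lambda/e$ for all $p$ and $t$. **In Sections 3–5, constants do not depend on $p$.**

If $\|f\|_{2p}\le\Lambda/e$, then $\int(|f|/\Lambda)^{2p}\le\varepsilon^2$. Hence
$$\|(|f|-\Lambda)_+\|_2\le\Lambda\varepsilon,\qquad\|(|f|-\Lambda)_+\|_1\le\Lambda\varepsilon^2. \tag{3.1}$$
In particular,
$$\int G^2|\operatorname{div}v_t|\le\Lambda\big(\|G\|_2^2+\|G\|_\infty^2\,\varepsilon^2\big). \tag{3.2}$$

We use Osgood's argument in the following form.

**Lemma 3.1.** Let $D:[0,T]\to[0,\infty)$, $\delta\ge0$ and $C_1\ge1$. Suppose that, for every $p\ge1$,
$$D(t)\le C_1\big(D(s)+e^{-p}+\delta\big)\qquad\text{whenever }0\le t-s\le1/\Lambda_p. \tag{3.3}$$
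Put $d=D(0)+\delta$. Then $\sup D\le C(1+d)$. Moreover, $\sup D$ is bounded by a quantity that depends only on $d,C_1,B,\Theta,T$ and tends to $0$ with $d$. In particular, $D\equiv0$ if $d=0$. If $\Theta$ is bounded, then $\sup D\le C(d^\alpha+d)$ for some $\alpha>0$.

*Proof.* The first bound follows by iterating (3.3) with $p=1$.

Let $b=\log(3C_1)$ and $p\ge2b$, and suppose that $D(s),\delta\le e^{-p}$. After $j$ applications of (3.3) we have $D\le e^{jb-p}$. Taking $j=\lfloor p/(2b)\rfloor$ gives
$$D(t)\le e^{-p/2}\qquad\text{for }0\le t-s\le\tau(p):=\frac1{4bB\,\Theta(2p)}.$$
Apply this successively with $p=2^N,2^{N-1},\dots,2^{l+1}$, where $2^l\ge b$. We find that $d\le\exp(-2^N)$ implies $\sup D\le\exp(-2^l)$, provided $\sum_{i=l+1}^N\tau(2^i)\ge T$. By (1.4), such an $N$ exists for every $l$. If $\Theta$ is bounded, $N-l$ can be taken constant, which gives the power bound. ∎

**Lemma 3.2.** Let $0\le t-s\le1/\Lambda$. Let $g\ge0$ be lsc, and let $h\ge0$ be Borel in $(\tau,x)$ and lsc in $x$. Then
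$$G(x)=\min\Big\{1,\ g(X_{s,t}x)+\int_s^th_\tau(X_{\tau,t}x)\,d\tau\Big\}$$
satisfies
$$\|G\|_2\le2\Big(\|g\|_2+\int_s^t\|h_\tau\|_2\,d\tau+\varepsilon\Big).$$

*Proof.* Assume that the right side is finite, and consider first a mollified field. Let $z(\tau)$ be the value of $\|G\|_2^2$ when $t$ is replaced by $\tau$. Differentiating in Lagrangian coordinates and using (3.2) gives
$$z'\le2\sqrt z\,\|h_\tau\|_2+\Lambda(z+\varepsilon^2).$$
Gronwall's lemma for $\sqrt{z+\varepsilon^2}$ gives the claim, since $e^{1/2}<2$.

Now remove the mollification. By lower semicontinuity and Fatou's lemma, $G$ is pointwise at most the lower limit of its approximations. A second application of Fatou's lemma finishes the proof. ∎

Take $h=0$ and let $g$ be the indicator of an open set. By outer regularity and time reversal, every Borel set $E$ satisfies
$$|X_{t,s}E|^{1/2}\le2\big(|E|^{1/2}+\varepsilon\big)\qquad\text{if }|t-s|\le1/\Lambda. \tag{3.4}$$
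Lemma 3.1 then gives
$$|X_{t,s}E|\le C(1+|E|),\qquad|X_{t,s}E|\to0\ \text{ as }|E|\to0, \tag{3.5}$$
uniformly in $s,t\in[0,T]$ and in fields with the same bounds. In particular, the flow preserves null sets.

**Lemma 3.3.** Let $Z_j$ be flow maps of $\Theta$-fields with common bounds, and suppose that $Z_j\to Z$ locally uniformly. If $f_j\to f$ in $L^1$, then $f_j\circ Z_j\to f\circ Z$ in measure. If the sequence $f_j\circ Z_j$ is also bounded in each $L^q$, $1\le q<\infty$, then it converges in each $L^q$, $1<q<\infty$.

*Proof.* For open $U$, Fatou's lemma gives $|Z^{-1}U|\le\liminf|Z_j^{-1}U|$. By (3.5), preimages of small sets under $Z_j$ and $Z$ are therefore uniformly small.

For $\phi\in C_c$ we have $\phi\circ Z_j\to\phi\circ Z$ uniformly, because $|Z_j-\mathrm{id}|\le AT$. Given $\lambda>0$, we can choose $\phi$ so that $\{|f-\phi|>\lambda\}$ and, for large $j$, $\{|f_j-\phi|>\lambda\}$ have arbitrarily small measure. This proves convergence in measure. The last assertion follows from
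$$\int|F|^q\le\lambda^{q-1}\|F\|_1+|\{|F|>\lambda\}|^{1/2}\|F\|_{2q}^q.\qquad∎$$

**Lemma 3.4.** Let $v$ be a $\Theta$-field, and consider $\partial_tu+v\cdot\nabla u=0$ in the sense of (1.2).

(a) If $u_0\in L^1\cap L^\infty$, then $u_t=u_0\circ X_{0,t}$ is a weak solution in $L^\infty(0,T;L^1\cap L^\infty)$, and
$$\int u_t=\int u_0+\int_0^t\!\!\int u\operatorname{div}v. \tag{3.6}$$

(b) Every weak solution in $L^\infty(0,T;L^1\cap L^2)$ with datum $u_0\in L^1\cap L^2$ equals $u_0\circ X_{0,t}$ for a.e. $t$.

*Proof.* (a) Applying (3.5) to level sets gives $\|u_t\|_1\le C(\|u_0\|_1+\|u_0\|_\infty)$. The same bound holds for the mollified fields. Their solutions converge to $u_t$ in $L^2$ by Lemma 3.3, and their divergences converge in $L^2$. So (1.2) passes to the limit. Lemma 3.3 also gives $u\in C([0,T];L^2)$. Testing with large spatial cutoffs yields (3.6).

(b) We use the renormalization theorem of DiPerna and Lions [DL, §II.1]. If $v\in L^1_tW^{1,2}_{\rm loc}$ and $u\in L^\infty_tL^2$ is a weak solution, then $\beta(u)$ is a weak solution with datum $\beta(u_0)$ for every $\beta\in C^1$ with bounded derivative. This is a local statement and requires no bound on $\operatorname{div}v$.

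Thus $w=\arctan u-(\arctan u_0)\circ X_{0,t}$ is a bounded integrable weak solution with zero datum, and so is $w^2$. Testing with cutoffs shows that $z(t)=\int w_t^2$ has an absolutely continuous representative with $z(0)=0$. By (3.2), $z'\le\Lambda(z+\pi^2\varepsilon^2)$. Lemma 3.1, applied to $\sqrt z$, gives $z=0$. ∎

From now on we fix a Borel representative of $\rho_0$ and write each Yudovich solution as $\rho_t=\rho_0\circ X_{0,t}$. By Lemma 3.3 and Fatou's lemma, its norm bounds hold for every $t$, and $\rho\in C([0,T];L^q)$ for $1<q<\infty$. By (2.2), $v$ is jointly continuous.

## 4. Comparing two solutions

### 4.1. A distance from the identity

For a homeomorphism $\Phi=\mathrm{id}+\xi$ of $\mathbb R^n$ with $\xi$ bounded, define
$$Q(x,y)=\min\Big\{1,\frac{|\xi(x)-\xi(y)|}{|x-y|}\Big\},\qquad g(x)=\sup_{r>0}\frac1{|B_r|}\int_{B(x,r)}Q(x,y)\,dy,\qquad D=\|g\|_2.$$
If $z$ lies in the ball with diameter $[x,y]$, then $Q(x,y)\le Q(x,z)+Q(y,z)$. Averaging over this ball gives
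$$Q(x,y)\le2^n\big(g(x)+g(y)\big). \tag{4.1}$$
Conversely,
$$Q(x,y)\le F(x)+F(y)\ \text{ for all }x\ne y\quad\Longrightarrow\quad D\le\|F+MF\|_2\le C\|F\|_2. \tag{4.2}$$

**Lemma 4.1.** Suppose that $D<\infty$. Let $c_0=2^{-n-2}n^{-1/2}$ and $\Gamma=\{g\le c_0\}$. There is a map $\Psi=\mathrm{id}+\eta$ that agrees with $\Phi$ on $\Gamma$, and
$$\operatorname{Lip}\eta\le\tfrac12,\qquad\|\nabla\eta\|_2\le CD,\qquad|\Gamma^c|\le CD^2.$$
Moreover, $|\Phi^{-1}E|\le C(|E|+D^2)$ for every Borel set $E$.

*Proof.* The function $g$ is lsc, so $\Gamma$ is closed. Chebyshev's inequality bounds $|\Gamma^c|$. By (4.1), $\xi$ is $1/(2\sqrt n)$-Lipschitz on $\Gamma$. Extend it by
$$\eta^i(x)=\inf_{y\in\Gamma}\Big(\xi^i(y)+\frac{|x-y|}{2\sqrt n}\Big). \tag{4.3}$$
Then $\operatorname{Lip}\eta\le\frac12$.

On $\Gamma^c$ we have $g>c_0$, so $|\nabla\eta|\le Cg$ a.e. there. Let $x\in\Gamma$ be a density point at which $\eta$ is differentiable. Letting $r\to0$ in the definition of $g$ shows that $g(x)$ is at least the average of $|\nabla\eta(x)e|$ over unit vectors $e$. So $|\nabla\eta|\le Cg$ a.e. on $\Gamma$ as well.

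Finally, $\Phi^{-1}E\subset\Gamma^c\cup\Psi^{-1}E$. ∎

### 4.2. The main estimate

Let $\rho,\tilde\rho\in L^\infty(0,T;Y^\Theta)$ be solutions, possibly with different data. Enlarge $B$ so that $m_t,\tilde m_t,\rho_t,\tilde\rho_t$ all have $L^{2p}$ norm at most $\Lambda/e$. Apply the definitions above to
$$\Phi_t=\tilde X_t\circ X_t^{-1}.$$
This gives $\xi_t,Q_t,g_t$ and $D(t)$, with $D(0)=0$. The function $g$ is lsc in $(t,x)$, so $D$ is lsc. Put
$$\sigma_t=\tilde\rho_t\circ\Phi_t-\rho_t=(\tilde\rho_0-\rho_0)\circ X_{0,t},\qquad\delta=\sup_{t\le T}\|\sigma_t\|_2,$$
and assume that $\delta<\infty$.

**Proposition 4.2.** The function $D$ is bounded and satisfies (3.3), with $C_1$ depending only on $k$.

*Proof.* For labels $a\ne b$, write
$$x=X_\tau a,\qquad y=X_\tau b,\qquad\tilde x=\tilde X_\tau a,\qquad\tilde y=\tilde X_\tau b.$$
The function $\tau\mapsto Q_\tau(x,y)$ is Lipschitz. Denote its derivative by $\dot Q$. For a.e. $\tau$, either $\dot Q=0$, or else $Q<1$ and
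$$\dot Q\le\frac{|\tilde v(\tilde x)-v(x)-\tilde v(\tilde y)+v(y)|}{|x-y|}+Q\,\big(m(x)+m(y)\big). \tag{4.4}$$
When $Q<1$ we have $|\tilde x-\tilde y|\le2|x-y|$. So in both cases
$$\dot Q\le2\big(m(x)+m(y)+\tilde m(\tilde x)+\tilde m(\tilde y)\big). \tag{4.5}$$

**Step 1: integrating a pointwise bound.** Let $0\le t-s\le1/\Lambda$ and $D(s)<\infty$. Let $h,\tilde h$ be as in Lemma 3.2. Suppose that, for all $a\ne b$ and a.e. $\tau\in[s,t]$,
$$\dot Q\le h_\tau(x)+h_\tau(y)+\tilde h_\tau(\tilde x)+\tilde h_\tau(\tilde y). \tag{4.6}$$
We claim that
$$D(t)\le C\Big(D(s)+\varepsilon+\int_s^t\big(\|h_\tau\|_2+\|\tilde h_\tau\|_2\big)\,d\tau\Big). \tag{4.7}$$

Define
$$G=\min\Big\{1,\ 2^ng_s\circ X_{s,t}+\int_s^th_\tau\circ X_{\tau,t}\,d\tau\Big\},\qquad\tilde G=\min\Big\{1,\int_s^t\tilde h_\tau\circ\tilde X_{\tau,t}\,d\tau\Big\}.$$
Integrate (4.6), and use (4.1) at time $s$ together with $Q_t\le1$. This shows that the hypothesis of (4.2) holds at time $t$ with $F=G+\tilde G\circ\Phi_t$. Lemma 3.2 bounds $\|G\|_2$ and $\|\tilde G\|_2$ by the right side of (4.7).

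Since $\Phi_t=\tilde X_{t,s}\circ\Phi_s\circ X_{s,t}$, (3.4) and Lemma 4.1 give
$$|\Phi_t^{-1}E|\le C\big(|E|+D(s)^2+\varepsilon^2\big).$$
Apply this to $E=\{\tilde G^2>\lambda\}$ and integrate over $0<\lambda<1$. We get $\|\tilde G\circ\Phi_t\|_2\le C(\|\tilde G\|_2+D(s)+\varepsilon)$, which proves (4.7).

By (4.5), we may use (4.7) with $h=2m$, $\tilde h=2\tilde m$ and $p=1$. Doing so on finitely many consecutive intervals shows that $D$ is bounded on $[0,T]$.

**Step 2: the relative velocity.** Lemma 4.1 now provides $\Gamma_\tau$ and $\Psi_\tau=\mathrm{id}+\eta_\tau$ for every $\tau$. The set $\{(\tau,y):y\in\Gamma_\tau\}$ is closed, so (4.3) is lsc, hence Borel, in $(\tau,x)$. Put
$$w_\tau=\tilde v_\tau\circ\Psi_\tau-v_\tau.$$
This function is jointly Borel, and it is continuous and $W^{1,2}_{\rm loc}$ in $x$. We claim that
$$\|\nabla w_\tau\|_2\le C\Lambda\big(D(\tau)+\varepsilon\big)+C\delta. \tag{4.8}$$

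Drop $\tau$, and let $f^\Lambda$ denote the truncation of $f$ to $[-\Lambda,\Lambda]$. The function $|\tilde\rho^\Lambda\circ\Psi-\rho^\Lambda|$ is at most $|\sigma|$ on $\Gamma$ and at most $2\Lambda$ on $\Gamma^c$. Together with (3.1), this gives
$$\|\tilde\rho-\rho^\Lambda\circ\Psi^{-1}\|_2+\|\rho-\rho^\Lambda\|_2\le C\Lambda(D+\varepsilon)+C\delta.$$
Now write
$$(\nabla\tilde v)\circ\Psi-\nabla v=\big(R(\tilde\rho-\rho^\Lambda\circ\Psi^{-1})\big)\circ\Psi+\Big[\big(R(\rho^\Lambda\circ\Psi^{-1})\big)\circ\Psi-R\rho^\Lambda\Big]+R(\rho^\Lambda-\rho).$$
The first and last terms are controlled by the preceding bound. By Lemma 2.2, the bracket has $L^2$ norm at most $C\Lambda D$. Finally,
$$\nabla w=\big((\nabla\tilde v)\circ\Psi-\nabla v\big)\nabla\Psi+\nabla v\,\nabla\eta,$$
and $|\nabla v||\nabla\eta|\le\Lambda|\nabla\eta|+C(m-\Lambda)_+$. With (3.1), this proves (4.8).

**Step 3: the improved pointwise bound.** Put $m^+=(m-\Lambda)_+$ and $\tilde m^+=(\tilde m-\Lambda)_+$.

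If $x,y\in\Gamma_\tau$, the numerator in (4.4) is $|w(x)-w(y)|$. By (2.3), (4.1) and $Q\le1$,
$$\dot Q\le C_n\big(M\nabla w(x)+M\nabla w(y)\big)+2^{n+1}\Lambda\big(g(x)+g(y)\big)+m^+(x)+m^+(y).$$
Otherwise $g(x)+g(y)>c_0$, and (4.5) gives
$$\dot Q\le\frac{8\Lambda}{c_0}\big(g(x)+g(y)\big)+2\big(m^+(x)+m^+(y)+\tilde m^+(\tilde x)+\tilde m^+(\tilde y)\big).$$
So (4.6) holds with
$$h=C_nM\nabla w+C\Lambda g+2m^+,\qquad\tilde h=2\tilde m^+.$$
Both functions are Borel, and lsc in $x$. By (4.7), (4.8) and (3.1),
$$D(t)\le C\big(D(s)+\varepsilon+\delta\big)+C\Lambda\int_s^tD(\tau)\,d\tau\qquad\text{for }0\le t-s\le1/\Lambda.$$
Gronwall's lemma on this interval gives (3.3). ∎

**Proof of Theorem 2.** If the data agree, then $\delta=0$. Proposition 4.2 and Lemma 3.1 give $D\equiv0$, so each $\Phi_t$ is a translation. Since $\tilde\rho_t\circ\Phi_t=\rho_t$ and $K$ commutes with translations, $\tilde v_t\circ\Phi_t=v_t$. Hence $\partial_t(\tilde X_t-X_t)=0$. Thus $\tilde X=X$ and $\tilde\rho=\rho$. ∎

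## 5. Bounded data: proof of Theorem 1

Uniqueness is Theorem 2 with $\Theta=1$. The representation by the flow is Lemma 3.4.

### Existence

For $j\ge1$, let $\tau_j(t)=\lfloor jt\rfloor/j$. On successive intervals of length $1/j$, define
$$v_t^j=K\rho^j_{\tau_j(t)},\qquad\rho_t^j=\rho_0\circ X^j_{0,t},$$
where $X^j$ is the flow of $v^j$. Lemma 3.4(a) justifies each step. Apply (3.6) to $|\rho^j|$, and use the $L^2$ bound for $R$:
$$\|\rho_t^j\|_1\le\|\rho_0\|_1+C\int_0^t\|\rho_s^j\|_2\|\rho^j_{\tau_j(s)}\|_2\,ds\le\|\rho_0\|_1+C\|\rho_0\|_\infty\int_0^t\sup_{s'\le s}\|\rho_{s'}^j\|_1\,ds.$$
Hence $\|\rho_t^j\|_1\le\|\rho_0\|_1e^{Ct\|\rho_0\|_\infty}$, while $\|\rho_t^j\|_\infty=\|\rho_0\|_\infty$.

The fields $v^j$ therefore have common bounds. Along a subsequence, $X^j_{t,s}\to X_{t,s}$ locally uniformly in $(t,s,x)$. By Lemma 3.3, both $\rho_t^j$ and $\rho^j_{\tau_j(t)}$ converge to $\rho_t:=\rho_0\circ X_{0,t}$ in $L^q$ for $1<q<\infty$. So, for each $t$, $v_t^j\to K\rho_t$ uniformly and $\operatorname{div}v_t^j\to\operatorname{div}K\rho_t$ in $L^2$. Dominated convergence gives (1.2), and the norm bounds pass to the limit.

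The same argument, with $\tau_j(t)=t$, proves the following statement.

> **(C)** If solutions $\rho^j$ are bounded in $L^\infty(0,T;Y^\Theta)$ and $\rho_0^j\to\rho_0$ in $L^1$, then a subsequence converges to a solution in $L^\infty(0,T;Y^\Theta)$ with datum $\rho_0$. The convergence holds in $L^q$, $1<q<\infty$, at each time.

### Stability

Let $d=\|\tilde\rho_0-\rho_0\|_1$. The left side of (1.3) is bounded, so we may assume that $d$ is small. The exponent $\alpha>0$ may decrease from line to line.

By (3.6) and (3.2), $z=\|\sigma_t\|_2^2$ satisfies $z'\le\Lambda(z+C\varepsilon^2)$ and $z(0)\le Cd$. Lemma 3.1 gives $\delta\le Cd^\alpha$. Proposition 4.2 and Lemma 3.1 then give $\sup D\le Cd^\alpha$.

Fix $t$, and let $\Gamma,\eta,\Psi,w$ be as in Section 4. Interpolation gives $\|\nabla\eta\|_{2n}\le Cd^\alpha$. By Morrey's inequality,
$$|\eta(x)-\eta(y)|\le Cd^\alpha|x-y|^{1/2}.$$
The function $F=(\tilde\rho\circ\Psi)\det\nabla\Psi-\rho$ is bounded in $L^1\cap L^\infty$ and satisfies $\|F\|_2\le C(D+\delta)$. Hence $\|F\|_{3/2}+\|F\|_{2n}\le Cd^\alpha$. A change of variables gives
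$$w(x)=\int k(\Psi x-\Psi y)F(y)\,dy+\int\big[k(\Psi x-\Psi y)-k(x-y)\big]\rho(y)\,dy.$$
The first integral is $O(d^\alpha)$ by (2.2). The bracket is at most $Cd^\alpha|x-y|^{1/2-n}$ in absolute value. So $\|w\|_\infty\le Cd^\alpha$.

Let $\omega(r)=Cr(1+\log^+(1/r))$ be a modulus of continuity for both velocities, and let $\Delta(t)=\|\tilde X_t-X_t\|_\infty$. On $\Gamma$ we have $|\tilde v-v|\le|w|+\omega(\Delta)$. Every point lies within distance $CD^{2/n}$ of $\Gamma$. Therefore
$$\|\tilde v_t-v_t\|_\infty\le Cd^\alpha+\omega(\Delta(t)),\qquad\Delta(t)\le Cd^\alpha+2\int_0^t\omega(\Delta(s))\,ds.$$
The classical Osgood inequality gives (1.3).

Finally, let $\rho_0^j\to\rho_0$ in $L^1$, with a uniform $L^\infty$ bound, and let $t_j\to t$. By (1.3), $v^j\to v$ uniformly, so $X^j_{0,t_j}\to X_{0,t}$ locally uniformly. Lemma 3.3 gives $\rho^j_{t_j}\to\rho_t$ in $L^q$. This proves convergence in $C([0,T];L^q)$. ∎

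## 6. Unbounded data: proof of Theorem 3

For $f\in L^1$ and $a>0$, put
$$W_a(\lambda)=\exp(e^{a\lambda}),\qquad I_a(f)=\int_1^\infty W_a(\lambda)\,|\{|f|>\lambda\}|\,d\lambda.$$

**Lemma 6.1.** If $\kappa(f)<1/a$, then $I_a(f)<\infty$. Conversely,
$$\|f\|_p\le\|f\|_1^{1/p}+\big(pI_a(f)\big)^{1/p}\,\frac{\log(ep)}a, \tag{6.1}$$
so $I_a(f)<\infty$ implies $\kappa(f)\le1/a$.

*Proof.* Choose $a'>a$ and $\kappa'>\kappa(f)$ with $a'\kappa'<1$. For large $\lambda$, Chebyshev's inequality with $p=e^{a'\lambda}$ gives $|\{|f|>\lambda\}|\le(a'\kappa')^{e^{a'\lambda}}$. This proves the first claim.

For the second, write $a\lambda=\log p+u$. Then
$$\lambda W_a(\lambda)^{-1/p}=a^{-1}(\log p+u)\exp(-e^u)\le a^{-1}\log(ep).$$
Insert this into $\|f\|_p^p\le\|f\|_1+p\int_1^\infty\lambda^p\,|\{|f|>\lambda\}|\,d\lambda$. ∎

Consider first a bounded solution. Put $N(t)=\|\rho_t\|_1$ and $\mu(t,\lambda)=|\{|\rho_t|>\lambda\}|$. By (3.6),
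$$\partial_t\mu=\int_{\{|\rho|>\lambda\}}\operatorname{div}v.$$
For $\lambda\ge1$, split $\rho=\rho^\lambda+(\rho-\rho^\lambda)$, and note that $\|\rho^\lambda\|_p\le\lambda N^{1/p}$. For $p\ge2$, Hölder's inequality and (2.1) give
$$\partial_t\mu\le Cp\lambda N^{1/p}\mu^{1-1/p}+C\mu^{1/2}\|\rho-\rho^\lambda\|_2.$$
Since $N^{1/p}\mu^{1-1/p}\le e(\mu+Ne^{-p})$, we obtain
$$\partial_t\mu\le C_2\,p\lambda\big(\mu+Ne^{-p}\big)+C_2\int_\lambda^\infty(\lambda'-\lambda)\,\mu(t,\lambda')\,d\lambda', \tag{6.2}$$
where $C_2>0$ depends only on $k$. Set $C_*=2C_2$.

Now let $\rho_0$ and $T$ be as in the theorem. Choose $a_0$ with $C_*T<a_0<1/\kappa(\rho_0)$, and put $a(t)=a_0-C_*t$. Consider the global solution whose datum is the truncation of $\rho_0$ to $[-j,j]$. For this solution let $I(t)=I_{a(t)}(\rho_t)$.

Use (6.2) with $p=2e^{a(t)\lambda}$. Then $\partial_tW_{a(t)}=-C_2p\lambda W_{a(t)}$, which cancels the term $C_2p\lambda\mu$. For $\lambda\le\lambda'$ we also have $W_a(\lambda)\le W_a(\lambda')e^{-a(\lambda'-\lambda)}$. Hence
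$$I'\le2C_2N\int_1^\infty\lambda e^{a\lambda}\exp(-e^{a\lambda})\,d\lambda+C_2a^{-2}I\le C(N+I).$$
By (3.6), $N'\le C\|\rho_t\|_2^2\le C(N+I)$ as well. These constants depend only on $k$, $a_0$ and $a(T)$.

By Lemma 6.1, $N(0)+I(0)$ is bounded independently of $j$. By Gronwall's lemma, so is $N+I$ on $[0,T]$. Then (6.1) gives, uniformly in $j$,
$$\|\rho_t\|_p\le C^{1/p}+(Cp)^{1/p}\,\frac{\log(ep)}{a(t)}.$$
Statement (C) provides a solution with datum $\rho_0$ that satisfies the same bound. In particular, $\kappa(\rho_t)\le1/a(t)$.

To compare this solution with one in another class $Y^\Theta$, it suffices to check that $\max\{\Theta(p),\log(ep)\}$ is admissible. Condition (1.4) says that the nonincreasing sequence $c_i=1/\Theta(2^i)$ has divergent sum. By Cauchy condensation, $\sum_l2^lc_{2^l}=\infty$. Hence $\sum_l\min\{2^lc_{2^l},1\}=\infty$, and so $\sum_i\min\{c_i,1/i\}=\infty$, as required. Theorem 2 now gives uniqueness among all Yudovich solutions.

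Letting $a_0\uparrow1/\kappa(\rho_0)$ gives the bound on $\kappa(\rho_t)$. ∎

## 7. Blow-up: proof of Theorem 4

Let $k=1/(\pi z)$ and $\beta=4/\pi$. Given an increasing homeomorphism $\phi$ of $[0,\infty)$, set
$$\rho_0(re^{i\theta})=-\phi(\log(1/r))\operatorname{sgn}(\cos2\theta)\,\chi_{\{r<1\}}.$$
Suppose that a Yudovich solution exists on $[0,T]$.

Choose $r_0$ so that $L(z):=\log(r_0/|z|)\ge3$ on $X_t(\overline{B(0,1)})$ for all $t\le T$. For $\lambda\ge0$, let $B_\lambda=B(0,e^{-\phi^{-1}(\lambda)})$. Up to a null set, $X_t(B_\lambda)=\{|\rho_t|>\lambda\}$. Define
$$u(t,\lambda)=\log r_0+\int_0^{\phi^{-1}(\lambda)}e^{-\beta t\phi(s)}\,ds.$$

**Proposition 7.1.** There is a constant $C_3$, depending on the solution, such that for all $t\le T$ and $\lambda\ge0$,
$$\{L>e^{C_3t}u(t,\lambda)\}\subset X_t(B_\lambda)\subset\{L>e^{-C_3t}u(t,\lambda)\}. \tag{7.1}$$

*Proof.* **Symmetry.** The maps $\rho(z)\mapsto-\rho(iz)$ and $\rho(z)\mapsto\rho(\bar z)$ change the velocity to $-iv(iz)$ and $\overline{v(\bar z)}$, respectively. So they preserve the equation. They also fix $\rho_0$, and by Theorem 2 they fix the solution.

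The flow therefore commutes with $z\mapsto iz$ and $z\mapsto\bar z$. It fixes the origin, and it preserves both diagonals and each of the four sectors between them. Hence $\rho_t=-|\rho_t|\operatorname{sgn}(\cos2\theta)$.

**The radial velocity.** Averaging the Cauchy integral over the four rotations gives
$$\frac{v(z)}z=\frac1\pi\int\rho(w)\,\frac{w^2}{z^4-w^4}\,dA(w).$$
Write
$$\frac{w^2}{z^4-w^4}=-\frac{\chi_{\{|w|>|z|\}}}{w^2}+\frac1{z^2}\,\mathcal E(w/z),\qquad\mathcal E(\zeta)=\frac{\zeta^2}{1-\zeta^4}+\frac{\chi_{\{|\zeta|>1\}}}{\zeta^2}.$$
The function $\mathcal E$ has four singularities of order one and decays like $|\zeta|^{-6}$. So $\mathcal E\in L^1\cap L^{3/2}$. For $p\ge3$, its contribution to $v(z)/z$ is at most $C\|\rho\|_p|z|^{-2/p}$.

Take $p=L(z)$ and use $\Theta(p)=O(p)$. Whenever $3\le L(z)<\infty$, we get
$$\Big|\operatorname{Re}\frac{v(z)}z-J(z)\Big|\le C_3L(z),\qquad J(z)=\frac1\pi\int_{|w|>|z|}|\rho(w)|\,\frac{|\cos(2\arg w)|}{|w|^2}\,dA(w). \tag{7.2}$$
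Along a trajectory, $\frac d{dt}L=-\operatorname{Re}(v/z)$.

**Inner and outer radii.** Let $\ell^+(t,\lambda)$ and $\ell^-(t,\lambda)$ be the maximum and the minimum of $L$ on $X_t(\partial B_\lambda)$. Then
$$\{L>\ell^+\}\subset X_t(B_\lambda)\subset\{L>\ell^-\}. \tag{7.3}$$
Both functions are continuous, nondecreasing in $\lambda$, and Lipschitz in $t$ for fixed $\lambda$. They equal $u$ at $t=0$.

In $J$, write $|\rho|=\int_0^\infty\chi_{\{|\rho|>\lambda'\}}\,d\lambda'$. Use (7.3) and $\int_0^{2\pi}|\cos2\theta|\,d\theta=4$. At points $z^\pm$ where $\ell^\pm(t,\lambda)$ is attained, this gives
$$J(z^+)\ge\beta\int_0^\lambda\big(\ell^+(t,\lambda)-\ell^+(t,\lambda')\big)\,d\lambda',\qquad J(z^-)\le\beta\int_0^\lambda\big(\ell^-(t,\lambda)-\ell^-(t,\lambda')\big)\,d\lambda'.$$
At an interior time where $\ell^\pm(\cdot,\lambda)$ is differentiable, its derivative equals that of $L$ along the trajectory through $z^\pm$. So (7.2) yields, for a.e. $t$,
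$$\pm\Big[\partial_t\ell^\pm+\beta\int_0^\lambda\big(\ell^\pm(t,\lambda)-\ell^\pm(t,\lambda')\big)\,d\lambda'\Big]\le C_3\ell^\pm.$$

**Comparison.** By Fubini's theorem,
$$\partial_tu+\beta\int_0^\lambda\big(u(t,\lambda)-u(t,\lambda')\big)\,d\lambda'=0.$$
Each of the two functions $y=\pm(e^{\mp C_3t}\ell^\pm-u)$ therefore vanishes at $t=0$ and satisfies
$$\partial_ty+\beta\lambda y\le\beta\int_0^\lambda y(t,\lambda')\,d\lambda'.$$
It follows that $y(t,\lambda)\le\beta\int_0^t\int_0^\lambda y_+$. Gronwall's lemma, applied to $\max_{\lambda\le H}y_+$ for each $H$, gives $y\le0$. With (7.3), this proves (7.1). ∎

**Proof of (a).** Here $\phi(s)=\log(1+s)$. Thus
$$u(t,\lambda)=\log r_0+\frac{e^{(1-\beta t)\lambda}-1}{1-\beta t}\quad(\beta t<1),\qquad u(1/\beta,\lambda)=\log r_0+\lambda.$$
For $\beta t<1$, (7.1) bounds $|\{|\rho_t|>\lambda\}|$ above and below by expressions of the form $C\exp(-c\,e^{(1-\beta t)\lambda})$. By Lemma 6.1, $\kappa(\rho_t)=(1-\beta t)^{-1}$, whatever the values of the constants. The same computation for the datum gives $\kappa(\rho_0)=1$.

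Theorem 3 provides a local solution. Suppose that its maximal time of existence in $Y^{\log(ep)}$ is less than $1/\beta$. Then $\kappa(\rho_t)$ stays bounded up to that time. Restarting shortly before it with Theorem 3 extends the solution, a contradiction. So the solution exists on $[0,T]$ for every $T<1/\beta=\pi/4$.

Conversely, suppose that a Yudovich solution exists on $[0,1/\beta]$. Then (7.1) gives $|\{|\rho_{1/\beta}|>\lambda\}|\ge ce^{-C\lambda}$. Taking $\lambda=p$, we obtain $\|\rho_{1/\beta}\|_p\ge c'p$ for all $p\ge1$. This contradicts (1.4).

**Proof of (b).** The function $\Xi(p)/\log(ep)$ has a positive lower bound and tends to infinity. So there is a positive, concave, nondecreasing, unbounded function $\gamma$ on $[0,\infty)$ with $\gamma(p)\le\Xi(p)/\log(ep)$ for $p\ge1$. One can take $\gamma$ piecewise linear with sufficiently sparse nodes.

Put $\phi(s)=\gamma(s)\log(1+s)$. Concavity of the two factors gives
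$$\phi(s)\le\phi(p)(1+s/p)^2\le4\phi(p)e^{s/p}.$$
Hence
$$\|\rho_0\|_p^p=2\pi\int_0^\infty\phi(s)^pe^{-2s}\,ds\le2\pi\big(4\phi(p)\big)^p,$$
and so $\|\rho_0\|_p\le C\,\Xi(p)$.

Since $\phi(s)/\log s\to\infty$, the function $u(T,\cdot)$ is bounded for every $T>0$. If a Yudovich solution existed on $[0,T]$, then by (7.1) a fixed disc would lie in $X_T(B_\lambda)$ for every $\lambda$. But $X_T$ is a homeomorphism, so the intersection of these sets is a single point. This contradiction completes the proof. ∎
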